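\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Distortion and optimal transportation]{Integrable distortion regularizes optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth nondegenerate cost, subject to no curvature condition, we show that an optimal map between $n$-manifolds is a diffeomorphism exactly when it is continuous (or Sobolev) and its distortion lies in $L^{n/2}$. The exponent is sharp for every cost violating the weak Ma--Trudinger--Wang condition. Sharp Sobolev and H\"older thresholds follow. For $n=2$ and smooth data, the calibrated graph of any continuous optimal map is a smooth surface, and the singular set of the map has dimension at most one.
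\end{abstract}
\maketitle

\section{Introduction}

This article gives a necessary and sufficient condition for an individual optimal map to be smooth, valid for every nondegenerate cost.

Let $\rho$ and $\bar\rho$ be positive probability densities on manifolds $M$ and $\bar M$ of dimension $n\ge2$. An optimal map $F:M\to\bar M$ minimizes $\int c(x,F(x))\rho(x)\,dx$ among maps pushing $\rho$ forward to $\bar\rho$. It is determined by a potential $u$ through $Du(x)=-Dc(x,F(x))$. Kim, McCann and Warren \cite{KMW} found a metric of signature $(n,n)$ on $M\times\bar M$ in which the graph of $F$ is calibrated and has volume form $\rho$. To this graph we attach the \emph{distortion} and the \emph{energy}
\begin{equation}\label{eq:energy}
H=|DF|\,|(DF)^{-1}|,\qquad \mathcal E(\Omega)=\int_\Omega H^{n/2}\rho\,dx .
\end{equation}
The cross-curvature of the ambient space, evaluated on an orthonormal frame of the graph, is $O(H)$. Thus $\mathcal E$ plays the part of the scale-invariant integral $\int|\mathrm{Rm}|^{n/2}$ in Riemannian regularity theory. In rough terms, our main results (Theorems \ref{th:main} and \ref{th:sharp}) say the following.

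\begin{theorem}\label{th:intro}
Let the densities be H\"older continuous, and suppose that mass is transported away from the cut locus and the boundary. An optimal map is a diffeomorphism if and only if it is continuous (or of class $W^{1,1}$) and has locally finite energy. In that case $|DF|\le Ce^{C\mathcal E}$ locally. It is also enough that
\[
u\in W^{2,n^2/2}\qquad\text{or}\qquad u\in C^{1,\alpha},\quad \alpha>1-\frac2{n+1}.
\]
The exponent $n/2$ in \eqref{eq:energy} cannot be lowered for any cost violating the weak Ma--Trudinger--Wang condition. The other two exponents cannot be lowered for squared distance on a negatively curved manifold.
\end{theorem}

A graph can be a smooth submanifold at points where the map is singular. In two dimensions this always happens (Theorem \ref{th:surface} and Corollary \ref{cor:surface}).

\begin{theorem}
Let $n=2$ and let the cost and the densities be smooth. Over any open set where the optimal map is continuous, its graph is a smooth surface and its singular set has Hausdorff dimension at most one.
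\end{theorem}

Ma, Trudinger and Wang \cite{MTW,TW} proved regularity under a curvature condition on the cost, and Loeper \cite{L} showed that its weak form (A3w) is necessary if all optimal maps are to be continuous. Kim and McCann \cite{KM} identified the condition with a pseudo-Riemannian curvature inequality. Brendle, L\'eger, McCann and Rankin \cite{BLMR} later recovered interior estimates from the maximality of the graph. A recent preprint \cite{OAI} obtains bi-H\"older maps on every closed manifold satisfying (A3w). These results concern a restricted class of costs: (A3w) fails as soon as one sectional curvature is negative.

For other costs, De Philippis and Figalli \cite{DF15} proved smoothness off a closed null set; see also \cite{OPR}, and \cite{CF} for costs close to the quadratic one. Finer estimates on the size of the singular set were asked for in \cite{DF14}. Chen, Li, Li, Liu and Wu \cite{CLLLW} have obtained the bound $n-1$ for the quadratic cost on smooth domains. Our second theorem gives that bound for continuous maps of surfaces and arbitrary smooth costs.

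The closest relatives of Theorem \ref{th:intro} concern the equation $\det D^2u=f(x)$. There Urbas \cite{U} proved regularity if $u\in C^{1,\alpha}$ with $\alpha>1-2/n$, or $u\in W^{2,p}$ with $p>n(n-1)/2$, and Collins and Mooney \cite{CM} reached the Sobolev endpoint. Bhattacharya and Shankar \cite{BS} have H\"older criteria for Lagrangian mean curvature equations. The Heinz--Lewy example (see \cite{S}) shows that the thresholds must change once the equation involves the gradient.

Our proof shows that around each regular point the Hessian is almost constant on an ellipsoid of volume comparable to $H^{-n/2}$. Every such ellipsoid carries a definite amount of energy, and they accumulate at any singular point. The reduction to the Monge--Amp\`ere equation by affine rescaling follows Caffarelli \cite{C} and De Philippis and Figalli \cite{DF15}. The link between planar Monge--Amp\`ere equations and pseudoholomorphic curves is classical \cite{KLR,Lab}; we apply it to weak solutions, through the Lipschitz parametrization of \cite{AA,MPW}.

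Section 2 develops the regularity theory of calibrated graphs without boundary. Section 3 applies it to optimal transportation, and Section 4 contains the examples.

\section{Calibrated Cycles and Their Distortion}

The manifolds $M,\bar M$ have no boundary and carry fixed Riemannian metrics, used to measure norms. The cost $c$ is continuous on $M\times\bar M$ and smooth on an open set $N$. We write $D$ and $\bar D$ for derivatives in $x\in M$ and $y\in\bar M$, and assume on $N$ that
\begin{gather}
y\mapsto Dc(x,y)\ \text{ and }\ x\mapsto\bar Dc(x,y)\ \text{ are injective},\tag{A1}\\
\det D\bar Dc\ne0.\tag{A2}
\end{gather}
Then $(x,y)\mapsto(x,-Dc(x,y))$ is a diffeomorphism of $N$ onto an open subset of $T^*M$. Its inverse is written $y=y(x,p)$. The densities are positive and of class $C^\theta_{\loc}$, where $0<\theta<1$. The letters $\rho,\bar\rho$ also denote the corresponding measures.

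\begin{definition}
A \emph{calibrated cycle} over an open set $\Omega\subset M$ consists of a locally semiconvex function $u$ on $\Omega$ and a set $\Gamma\subset N\cap(\Omega\times\bar M)$ such that
\begin{enumerate}
\item[(C1)] $\partial u(x)=\{-Dc(x,y):(x,y)\in\Gamma\}$ for every $x\in\Omega$;
\item[(C2)] $u(x')+c(x',y)\ge u(x)+c(x,y)$ for $(x,y)\in\Gamma$ and $x'\in\Omega$;
\item[(C3)] $\bar\rho(\Gamma(E))=\rho(E)$ for every Borel set $E\subset\Omega$.
\end{enumerate}
Here $\Gamma(E)=\{y:(x,y)\in\Gamma\text{ for some }x\in E\}$. A point is \emph{regular} if $u$ is $C^{2,\theta}$ near it, and \emph{singular} otherwise.
\end{definition}

Condition (C1) identifies $\Gamma$ with the whole graph of $\partial u$. That graph is a Lipschitz manifold without boundary, proper over $\Omega$, which explains the word ``cycle''. Where $u$ is differentiable we put $F(x)=y(x,Du(x))$. Where it is twice differentiable, $DF$ is defined by
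\begin{equation}\label{eq:W}
W:=D^2u+D^2c(x,F(x))=-D\bar Dc\;DF .
\end{equation}
So $H$ is defined almost everywhere.

We use the following facts on $\det D^2v=1$; see \cite{Fig,G}. Convex viscosity solutions are Aleksandrov solutions, and the comparison principle holds. On a bounded convex domain $S$, the solution with zero boundary values exists and is smooth inside. If $B_1\subset S\subset B_n$, its derivatives are bounded on compact subsets in terms of the distance to $\partial S$, and $C_n^{-1}I\le D^2v\le C_nI$ on $\{v\le\frac12\min v\}$. Finally, convex solutions on $\R^n$ are quadratic (J\"orgens, Calabi, Pogorelov).

\subsection{The equation}

Let $\det_+$ denote the product of the positive parts of the eigenvalues. The next two lemmas are standard in substance (compare \cite{C,DF15}). We include proofs to have them in the form we need.

\begin{lemma}\label{lem:visc}
The potential of a calibrated cycle is a viscosity solution of
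\begin{equation}\label{eq:MA}
\det{}_+\big(D^2u+A(x,Du)\big)=f(x,Du),
\end{equation}
where $A=D^2c$ and $f=|\det D\bar Dc|\,\rho(x)/\bar\rho(y)$ are evaluated at $y=y(x,p)$.
\end{lemma}

\begin{proof}
Let a smooth function $\varphi$ touch $u$ at $x_0$. Put $F_\varphi=y(x,D\varphi)$ and $W_\varphi=D^2\varphi+A(x,D\varphi)$.

Suppose that it touches from below and that $\det_+W_\varphi>f$ at $x_0$. We may take the contact to be strict. On a small ball $B$, the map $F_\varphi$ is injective and strictly increases mass, and $\varphi+c(\cdot,F_\varphi(x))$ is convex with minimum at $x$. For small $\eta>0$ let $E=\{u<\varphi+\eta\}\Subset B$. If $x\in E$, the minimum of $u+c(\cdot,F_\varphi(x))$ over $\bar B$ is attained in $E$. By (C1), $F_\varphi(E)\subset\Gamma(E)$, contradicting (C3).

Suppose that it touches from above and that $\det_+W_\varphi<f$ at $x_0$. Then $u$ is differentiable at $x_0$, and $W_\varphi(x_0)\ge0$ by (C2). Adding a small quadratic, we make the contact strict and $W_\varphi$ positive, so that $F_\varphi$ strictly decreases mass on a small ball $B$. Let $E=\{u>\varphi-\eta\}\Subset B$. If $(x,y)\in\Gamma$ and $x\in E$, then by (C2) the minimum of $\varphi+c(\cdot,y)$ over $\bar B$ is attained in $E$. Hence $\Gamma(E)\subset F_\varphi(E)$, again contradicting (C3).
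\end{proof}

In particular $W>0$ and $\det W=f$ wherever $u$ is twice differentiable.

\begin{lemma}\label{lem:pert}
There are $\eta_0,C>0$, depending on $n$ and $\theta$, with the following property. Let $u$ be a semiconvex viscosity solution of \eqref{eq:MA} in $B_2\subset\R^n$, with $|Du|\le L$. Suppose that
\[
\|A\|_{C^\theta(B_2\times\bar B_L)}+\|f-1\|_{C^\theta(B_2\times\bar B_L)}+\sup_{B_2}\big|u-\tfrac12|x|^2\big|\le\eta\le\eta_0 .
\]
Then $\|u-\frac12|x|^2\|_{C^{2,\theta}(B_1)}\le C\eta$.
\end{lemma}

\begin{proof}
The equation holds almost everywhere, so $u+|x|^2$ is convex. Move a given point of $\bar B_1$ to the origin, and let $A_0,f_0$ be the values of $A,f$ at some element of $\partial u(0)$. We construct quadratic polynomials $Q_j$ such that, with $r=\tau^j$,
\begin{equation}\label{eq:iter}
|u-Q_j|\le K\eta r^{2+\theta}\ \text{ on }B_r,\qquad \det(D^2Q_j+A_0)=f_0,
\end{equation}
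and $|D^2Q_{j+1}-D^2Q_j|\le CK\eta r^\theta$. The constants are chosen in the order $\tau,K,\eta_0$. For $Q_0$ we change the given paraboloid by $O(\eta)$.

Given $Q_j$, semiconvexity shows that $\partial u$ oscillates by at most $Cr$ on $B_{r/2}$. There $|A-A_0|+|f-f_0|\le\epsilon:=C\eta r^\theta$. Let $\ell$ be the affine part of $Q_j$, and set
\[
U(x)=r^{-2}(u-\ell)(rx)+\tfrac12(A_0+\epsilon I)x\cdot x,\qquad q(x)=\tfrac12(D^2Q_j+A_0)x\cdot x .
\]
On $B_{1/2}$ the function $U$ is convex, $\det D^2U\ge f_0-\epsilon$, and $|U-q|\le e+\epsilon$, where $e=K\eta r^\theta$. The convex set $S=\{U<1/100\}\cap B_{1/2}$ lies between $B_{1/8}$ and $B_{1/6}$. Solve $\det D^2v=f_0$ in $S$ with $v=0$ on $\partial S$. Then
\[
(1+C\epsilon)v+\epsilon(|x|^2-1)\le U-\tfrac1{100}\le(1-C\epsilon)v .
\]
The right inequality is the comparison principle. If the left one failed, a vertical translate $\varphi$ of its left side would touch $U$ from below inside $S$. Since $\det(D^2\varphi-2\epsilon I)>f_0+\epsilon$, this contradicts \eqref{eq:MA}.

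The function $v+\frac1{100}-q$ is therefore $O(e+\epsilon)$. In $B_{1/10}$ it solves a uniformly elliptic linear equation with uniformly smooth coefficients, so its $C^3(B_{1/20})$ norm is $O(e+\epsilon)$. The second order Taylor polynomial of $v+\frac1{100}$ at $0$ approximates $U$ on $B_\tau$ within $C(e+\epsilon)\tau^3+C\epsilon$. Subtracting $\frac12A_0x\cdot x$ and undoing the scaling gives $Q_{j+1}$, provided $\tau$ is small and $K$ is large. The resulting expansions, at all points of $\bar B_1$, give the estimate.
\end{proof}

\subsection{Choosing coordinates and scales}\label{S:coord}

Fix a compact set $K\subset N\cap(\Omega\times\bar M)$. Constants may depend on $K,\Omega,c,\rho,\bar\rho$, but not on the cycle. Around $(x_0,y_0)\in K\cap\Gamma$ take the coordinates
\[
X=\bar Dc(x_0,y_0)-\bar Dc(x,y_0),\qquad Y=D_Xc(x_0,y_0)-D_Xc(x_0,y).
\]
Replace $c$ by $c(x,y)-c(x,y_0)-c(x_0,y)+c(x_0,y_0)$, and $u$ by $u(x)+c(x,y_0)-u(x_0)-c(x_0,y_0)$. This preserves (C1)--(C3). Now $u\ge0=u(0)$ and
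\begin{equation}\label{eq:normal}
c=-X\cdot Y+R,\qquad R=\sum X_iX_jY_kY_l\,r_{ijkl}(X,Y),
\end{equation}
with $r_{ijkl}$ uniformly smooth on a neighborhood of fixed size.

Suppose that $u$ is twice differentiable at $x_0$. Then $W=D^2u(0)$. Let $\lambda_1\le\dots\le\lambda_n$ be its eigenvalues and put $\kappa=\lambda_n/\lambda_1\approx H(x_0)$. Since $\det W=\rho(0)/\bar\rho(0)\approx1$,
\begin{equation}\label{eq:eig}
\lambda_1\lesssim1\lesssim\lambda_n,\qquad \lambda_n\lesssim\kappa\lesssim\lambda_n^n .
\end{equation}
To \emph{rescale at height $h$} is to substitute
\[
X=\sqrt h\,W^{-1/2}X',\qquad Y=\sqrt h\,W^{1/2}Y',
\]
and to divide $u$ and $c$ by $h$. The two linear maps have norms $\sqrt{h/\lambda_1}$ and $\sqrt{h\lambda_n}$, both $O(\sqrt{h\kappa})$. By \eqref{eq:normal}, the rescaled remainder $R$ is $O(h\kappa)$ in every $C^j$ norm on bounded sets. Consequently, as $h\kappa\to0$, the rescaled charts exhaust $\R^n$, and
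\begin{equation}\label{eq:conv}
c\to-X'\cdot Y'\ \text{ in }C^\infty_{\loc},\qquad \rho,\bar\rho\to1\ \text{ in }C^\theta_{\loc},
\end{equation}
where both densities have been divided by the same constant. The convergence is uniform in the base point.

For a fixed point of twice differentiability, the rescaled potentials tend to $\frac12|X'|^2$ as $h\to0$. They are locally equi-Lipschitz by semiconvexity. Lemma \ref{lem:pert} applies, so \emph{almost every point is regular}, as in \cite{DF15}.

\subsection{What happens around a regular point}

The next proposition says that regularity persists up to the height at which the remainder in \eqref{eq:normal} can first be felt.

\begin{proposition}\label{prop:ell}
There is $\varepsilon>0$ with the following property. If $x_0$ is a regular point of a calibrated cycle and $(x_0,F(x_0))\in K$, then every point of the ellipsoid
\[
E(x_0)=\{X: WX\cdot X\le\varepsilon/\kappa\}
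\]
is regular, and $\frac12W\le D^2u\le2W$ on it.
\end{proposition}

\begin{proof}
Suppose that $\varepsilon=1/k$ fails for some cycle and some point. Let $h_k>0$ be the supremum of those $h$ for which the conclusion holds on $\{WX\cdot X\le h\}$. Then $h_k\kappa_k\le1/k$. Rescale at height $h_k$, and call the results $u_k,c_k,\Gamma_k$. We have \eqref{eq:conv}, and
\begin{equation}\label{eq:unit}
u_k\ge0=u_k(0),\qquad D^2u_k(0)=I,\qquad \tfrac12I\le D^2u_k\le2I\ \text{ in }B_1 .
\end{equation}
By (C1), (A1) and (C2), whenever $p_k\in\partial u_k(X_k)$ with $X_k$ and $p_k$ bounded,
\begin{equation}\label{eq:support}
u_k(X)\ge u_k(X_k)+p_k\cdot(X-X_k)-o(1),
\end{equation}
locally uniformly in $X$. Along a subsequence, $u_k$ epi-converges to a lower semicontinuous function $v:\R^n\to[0,\infty]$. This means that $\liminf u_k(X_k)\ge v(X)$ whenever $X_k\to X$, and that $u_k(X_k)\to v(X)$ for some such sequence.

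\emph{Step 1: $v$ is convex.} Fix $Z\in\R^n$ and $L>0$. Minimize $u_k+L|\cdot-Z|^2$ over $\bar B_{2|Z|+1}$. Comparison with the origin shows that a minimizer $X_k$ satisfies $|X_k-Z|\le|Z|$, so $2L(Z-X_k)\in\partial u_k(X_k)$. Passing to the limit in \eqref{eq:support} gives an affine minorant of $v$ whose value at $Z$ is at least $\inf(v+L|\cdot-Z|^2)$. This infimum tends to $v(Z)$ as $L\to\infty$. Hence $v$ is a supremum of affine functions. By \eqref{eq:unit} and convexity, its positive sublevel sets are compact and have interior.

\emph{Step 2: the set $D=\{v<\infty\}$ is open.} Let $v(X_0)=a<\infty$, and put
\[
S=\{v\le a+1\},\qquad P=\{p: p\cdot(Z-X_0)<1\text{ for all }Z\in S\}.
\]
Take a ball $B$ containing $S$ in its interior. For $p\in P$, convexity along rays from $X_0$ gives $v(Z)-p\cdot Z>v(X_0)-p\cdot X_0$ for all $Z\notin S$. So for large $k$ the function $u_k+c_k(\cdot,p)$ attains its minimum over $\bar B$ at an interior point. By (C1) and (A1), $p\in\Gamma_k(B)$. Fatou's lemma and (C3) now give $|P|\le|B|$. If $X_0$ lay on $\partial S$, the convex set $P$ would contain a ball and a ray, and its volume would be infinite. Thus $X_0$ is interior to $S$.

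\emph{Step 3: $u_k$ is equi-Lipschitz on each closed ball $B'\subset D$.} The graph of $\partial u_k$ over $B'$ is connected, since it is compact and has convex fibers. It contains a point with slope bounded independently of $k$: use Step 1 with $Z$ the center of $B'$ and $L$ large. If the slopes were unbounded, then for every large $L'$ there would be $X_k\in B'$ and $p_k\in\partial u_k(X_k)$ with $|p_k|=L'$, along a subsequence. By \eqref{eq:support}, $v$ would have a subgradient of length $L'$ at a point of $B'$. This is impossible for large $L'$.

\emph{Step 4: conclusion.} Now $u_k\to v$ locally uniformly in $D$. By Lemma \ref{lem:visc} and \eqref{eq:conv}, $\det D^2v=1$ in $D$. The sublevel sets of $v$ are compact subsets of $D$, so $v$ is smooth. Normalizing $\{v<a\}$ by an affine map, we see that the Hessians of $v$ at any two points of $\{v\le a/2\}$ are comparable, with a constant depending only on $n$. By \eqref{eq:unit}, $D^2v$ is bounded on $D$. Since $v\to\infty$ at $\partial D$, it follows that $D=\R^n$, and $v$ is quadratic.

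Lemma \ref{lem:pert}, after a linear change of variables and a dilation, shows that $u_k$ is regular on $B_2$ for large $k$ and converges to $v$ in $C^2(B_2)$. Therefore $D^2v=\lim D^2u_k(0)=I$. The conclusion of the proposition then holds at height $2h_k$ for large $k$, contrary to the choice of $h_k$.
\end{proof}

\begin{corollary}\label{cor:quantum}
After decreasing $\varepsilon$, there is $\varepsilon_0>0$ such that
\[
H\approx H(x_0)\ \text{ on }E(x_0),\qquad \mathcal E(E(x_0))\ge\varepsilon_0 .
\]
The ellipsoid contains the ball of radius $C^{-1}H(x_0)^{-1}$ about $x_0$, and its diameter is at most $CH(x_0)^{-1/(2n)}$.
\end{corollary}

\begin{proof}
Rescale at height $\varepsilon/\kappa$. By \eqref{eq:W}, the differential $G$ of the rescaled map differs on the unit ball by $O(\varepsilon)$ from a symmetric matrix between $\frac12I$ and $2I$. So $G$ and $G^{-1}$ have norm at most $3$, and their quadratic forms are at least $\frac13|\cdot|^2$. Since $DF=W^{1/2}GW^{1/2}$, we get $|DF|\approx\lambda_n$ and $|(DF)^{-1}|\approx1/\lambda_1$. The volume of the ellipsoid is comparable to $\kappa^{-n/2}$, which gives the energy bound. Its extreme semiaxes are $(\varepsilon/\kappa\lambda_n)^{1/2}$ and $(\varepsilon/\lambda_n)^{1/2}$, and \eqref{eq:eig} finishes the proof.
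\end{proof}

\begin{theorem}\label{th:cycle}
Let $(u,\Gamma)$ be a calibrated cycle over $\Omega$.
\begin{enumerate}
\item[(a)] Every neighborhood of a singular point has infinite energy.
\item[(b)] If $u\in C^{1,\alpha}$ near a point, with $\alpha>\frac{n-1}{n+1}$, then the point is regular.
\item[(c)] Let $\Omega''\Subset\Omega'\Subset\Omega$, and let $K$ contain the part of $\Gamma$ over $\Omega'$. Then
\[
\sup_{\Omega''}H\le C\exp\big(C\mathcal E(\Omega')\big),
\]
with $C$ depending only on these sets, the cost and the densities.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x_0$ be singular, and take regular points $x_k\to x_0$. No $E(x_k)$ contains $x_0$, so $H(x_k)\to\infty$ by Corollary \ref{cor:quantum}. The ellipsoids therefore shrink to $x_0$, and each has energy at least $\varepsilon_0$. This is incompatible with the integrability of $H^{n/2}$ near $x_0$, and proves (a).

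For (b), work in the coordinates at $x_k$ and put $\lambda=\lambda_n$, which tends to infinity. By \eqref{eq:eig}, $E(x_k)$ contains the segment from the origin in the top eigendirection $e$ of length $a=C^{-1}\lambda^{-(n+1)/2}$. Hence
\[
\partial_eu(ae)-\partial_eu(0)\ge\tfrac12\lambda a\gtrsim a^{(n-1)/(n+1)} .
\]
Since $a\to0$, this contradicts the H\"older bound.

For (c), assume that $\mathcal E=\mathcal E(\Omega')$ is finite, so that $H$ is continuous on $\Omega'$. Let $x\in\Omega''$, and let $B$ be a ball of fixed radius about $x$ whose double lies in $\Omega'$. Put $H_*=C(1+\mathcal E)^{2/n}$. For large $C$, there is a point of $B$ where $H\le H_*$, and the ellipsoids of points of $B$ where $H\ge H_*$ lie in $\Omega'$. For each $j\ge0$ with $L^jH_*\le H(x)$, choose $x_j\in B$ with $H(x_j)=L^jH_*$. If $L$ is a large constant, the ellipsoids $E(x_j)$ are disjoint, because $H$ is comparable to $H(x_j)$ on each. There are at most $\mathcal E/\varepsilon_0$ of them, and the estimate follows.
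\end{proof}

\subsection{Cycles of dimension two}

Here no assumption on the energy is needed.

\begin{theorem}\label{th:surface}
Let $n=2$ and $\rho,\bar\rho\in C^\infty$. Then every calibrated cycle $\Gamma$ is a smooth embedded surface in $N$. The singular set of its potential has Hausdorff dimension at most one.
\end{theorem}

\begin{proof}
We work in coordinates near a point of $\Gamma$, oriented so that $\det(-D\bar Dc)>0$, and regard $\rho,\bar\rho$ as $2$-forms. Choose $C$ so large that $U=u+C|x|^2$ is strongly convex and $2C>|D^2c|$. Put
\[
Z(x,y)=-Dc(x,y)+2Cx .
\]
By (C1), $Z$ maps $\Gamma$ locally onto an open set $V\subset\R^2$, with a Lipschitz inverse $\psi$. The first component of $\psi$ is the gradient of the Legendre transform of $U$. It follows that almost every tangent plane is Lagrangian for
\[
\omega=-\textstyle\sum c_{x^iy^j}\,dx^i\wedge dy^j .
\]
By (C2), it is also weakly spacelike: $-D\bar Dc(v,\bar v)\ge0$ for each of its vectors $(v,\bar v)$.

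We claim that $\psi^*\rho=\psi^*\bar\rho$ almost everywhere. Let $\pi,\bar\pi$ be the projections to $M,\bar M$. Almost every fiber of $\pi|_\Gamma$ is a single point, so (C3) gives $\rho(\pi S)=\bar\rho(\bar\pi S)$ for every Borel set $S\subset\Gamma$. The left side is additive in $S$. Hence disjoint sets have essentially disjoint images under $\bar\pi$, and almost every nonempty fiber of $\bar\pi|_\Gamma$ is a single point as well. The area formula gives $|\psi^*\rho|=|\psi^*\bar\rho|$. Where these are nonzero, the tangent plane is the graph of a linear map $L$ with $-D\bar Dc\,L$ symmetric and nonnegative. So $\det L\ge0$, and the signs agree.

Thus the complex $2$-form
\[
\Theta=\rho-\bar\rho+i\left(\frac{\rho(x)\bar\rho(y)}{\det(-D\bar Dc)}\right)^{1/2}\omega
\]
vanishes on almost every tangent plane. The factor multiplying $\omega$ is the conformal factor of \cite{KMW}. At any one point, linear changes of coordinates arrange $-D\bar Dc=I$ and $\rho(x)=\bar\rho(y)$. Then $\Theta$ is a positive multiple of $\alpha^1\wedge\alpha^2$, where
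\[
\alpha^1=dx^1-i\,dy^2,\qquad \alpha^2=dx^2+i\,dy^1 .
\]
So $\Theta$ has type $(2,0)$ for a smooth almost complex structure $J$, and the real planes on which it vanishes are the $J$-complex lines.

The quadratic form $dx\cdot dy=-\mathrm{Im}(\alpha^1\bar\alpha^2)$ is Hermitian of signature $(1,1)$. Hence the weakly spacelike complex lines at a point form a closed disc. On each of them $dZ$ is injective: if $dZ(v,\bar v)=0$, then $-D\bar Dc(v,\bar v)=D^2c(v,v)-2C|v|^2$, which forces $v=0$ and then $\bar v=0$. By connectedness and compactness, $dZ$ carries $J$ on all these lines to complex structures on $\R^2$ with the same orientation and bounded dilatation.

The measurable Riemann mapping theorem \cite{AIM} now gives a homeomorphism $\phi$ from a disc into $V$, of class $W^{1,q}_{\loc}$ for some $q>2$, such that $g=\psi\circ\phi$ is $J$-holomorphic. Such maps are smooth \cite[Appendix B]{MS}. If they are nonconstant, then at each point the first nonconstant Taylor term has the form $a\zeta^k$, with $a\ne0$ and $k\ge1$ \cite[Chapter 2]{MS}. Since $\psi$ is Lipschitz, $|\phi(\zeta)-\phi(0)|\gtrsim|\zeta|^k$. As $\phi=Z\circ g$, this shows that $dZ$ is injective on the complex line spanned by $a$, and that $\phi$ has local degree $\pm k$. But $\phi$ is a homeomorphism, so $k=1$. Thus $g$ is a smooth embedding onto an open piece of $\Gamma$.

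Finally, suppose that $x$ is not a critical value of $\pi|_\Gamma$. Its fiber is discrete, and is connected by (C1), so it is a single point. By properness, $\Gamma$ is a smooth graph over a neighborhood of $x$, and $x$ is regular. The critical values of a $C^\infty$ map between surfaces form a set of dimension at most one \cite[3.4.3]{Fed}.
\end{proof}

\section{Application to Optimal Transportation}

Let $\gamma$ be an optimal coupling of $\rho$ and $\bar\rho$ with finite cost, and assume that its support lies in $N$. Let $\Omega\subset M$ be an open set such that $\Gamma=\operatorname{spt}\gamma\cap(\Omega\times\bar M)$ projects properly to $\Omega$. If $\bar M$ is compact, we may take $\Omega=M$. For Euclidean domains, the assumption says that compact subsets of $\Omega$ are not transported to the boundary of the target.

\subsection{Solutions defining a cycle}

The support is $c$-cyclically monotone, so there is a potential $u$ satisfying (C2); see \cite[Theorem 5.10]{V}. By properness, $u$ is locally a maximum of uniformly smooth functions $-c(\cdot,y)+\text{const}$. It is therefore locally semiconvex on $\Omega$, and $-Dc(x,y)\in\partial u(x)$ for $(x,y)\in\Gamma$. By (A1), the fiber of $\Gamma$ is a single point $F(x)$ wherever $u$ is differentiable.

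The same argument with the factors exchanged, applied to compact pieces of $\operatorname{spt}\gamma$, shows that almost every $y$ has a single preimage. This gives (C3). The Jacobian equation $\det W=f$ holds almost everywhere \cite[Theorem 11.1]{V}, and $W\ge0$ by (C2). Only the equality in (C1) remains, and it can fail when $F$ is discontinuous.

\begin{proposition}\label{prop:closed}
The pair $(u,\Gamma)$ is a calibrated cycle over $\Omega$ if $F$ is continuous, or if $u\in W^{2,1}_{\loc}$ and $H\in L^{n/2}_{\loc}$.
\end{proposition}

\begin{proof}
If $F$ is continuous then $u\in C^1$, and (C1) is immediate. In the second case we adapt the argument which excludes cavitation in elasticity \cite{MQY}. On a coordinate ball $B\Subset\Omega$, let $U=u+C|x|^2$ be strongly convex, and put $Z=DU$. Since $\det W\approx1$, the product of the $j$ largest eigenvalues of $W$ is at most
\[
CH^{j(n-j)/n}\le CH^{n/4}.
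\]
As $0\le DZ\le W+C'I$, all minors of $DZ$, including its entries, lie in $L^2(B)$.

If $\beta$ is a closed $L^2$ form and $g\in W^{1,2}$, mollifying $g$ gives $d(g\beta)=dg\wedge\beta$. By induction, each form $dZ^{i_1}\wedge\dots\wedge dZ^{i_k}$ is closed. The set $V=\partial U(B)$ is open and connected, and $(\partial U)^{-1}:V\to B$ is Lipschitz. For $\varphi\in C_c^\infty(V)$, the function $\varphi(Z)$ has compact support in $B$, so
\[
\int_B(\partial_i\varphi)(Z)\det DZ\,dx=\pm\int_Bd(\varphi(Z))\wedge\bigwedge_{j\ne i}dZ^j=0 .
\]
Thus $Z_\#(\det DZ\,dx)$ is a constant multiple of Lebesgue measure on $V$. By the area formula, it is also Lebesgue measure restricted to $Z(G)$, for a set $G$ of full measure on which $u$ is differentiable. It is nonzero, so $Z(G)$ is dense in $V$. Every point of the graph of $\partial u$ is then a limit of points $(x,Du(x))$. Properness of $\Gamma$ gives (C1).
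\end{proof}

\subsection{The optimal map is regular}

We can now state the main theorem precisely.

\begin{theorem}\label{th:main}
In the setting of this section, let $\rho,\bar\rho\in C^{k,\theta}_{\loc}$ with $k\ge0$. The following are equivalent:
\begin{enumerate}
\item[(i)] $F$ is a $C^{k+1,\theta}_{\loc}$ diffeomorphism of $\Omega$ onto its image;
\item[(ii)] $F$ is continuous on $\Omega$ and $H\in L^{n/2}_{\loc}(\Omega)$;
\item[(iii)] $u\in W^{2,1}_{\loc}(\Omega)$ and $H\in L^{n/2}_{\loc}(\Omega)$;
\item[(iv)] $u\in W^{2,n^2/2}_{\loc}(\Omega)$;
\item[(v)] $u\in C^{1,\alpha}_{\loc}(\Omega)$ for some $\alpha>1-\frac2{n+1}$.
\end{enumerate}
When they hold, $|DF|+|(DF)^{-1}|\le C\exp(C\mathcal E(\Omega'))$ on $\Omega''$, with the notation and dependence of Theorem \ref{th:cycle}(c).
\end{theorem}

\begin{proof}
Clearly (i) implies the rest. Since $H\lesssim1+|D^2u|^n$, (iv) implies (iii). Under (ii), (iii) or (v), we have a calibrated cycle by Proposition \ref{prop:closed}, and every point is regular by Theorem \ref{th:cycle}. Equation \eqref{eq:MA} is then locally uniformly elliptic, and Schauder theory gives $u\in C^{k+2,\theta}_{\loc}$. So $F$ is a local diffeomorphism. It is injective, since otherwise two disjoint open sets would have overlapping images, contrary to (C3). The estimate follows from Theorem \ref{th:cycle}(c) and \eqref{eq:eig}.
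\end{proof}

\begin{corollary}\label{cor:surface}
Let $n=2$, with smooth densities. If $F$ is continuous on $\Omega$, its graph is a smooth surface, and $F$ is a smooth local diffeomorphism outside a relatively closed set of dimension at most one. If $u\in W^{2,2}_{\loc}(\Omega)$, that set is empty.
\end{corollary}

\begin{proof}
Combine Proposition \ref{prop:closed} with Theorems \ref{th:surface} and \ref{th:main}.
\end{proof}

For the H\"older criterion, no assumption about the cut locus is needed.

\begin{corollary}
Let $M=\bar M$ be a closed connected Riemannian manifold, $c=d^2/2$, and let $\rho,\bar\rho\in C^{k,\theta}$ be positive. If the Kantorovich potential is $C^{1,\alpha}$ with $\alpha>1-\frac2{n+1}$, then the optimal map avoids the cut locus and is a $C^{k+1,\theta}$ diffeomorphism of $M$.
\end{corollary}

\begin{proof}
Note that $\alpha>1/3$. Suppose that $(x,y)\in\operatorname{spt}\gamma$ and that $y$ is a cut point of $x$. We show, refining \cite[Proposition 2.5]{CMS}, that for some $\xi\in T_xM$, some $a>0$ and all small $s>0$,
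\begin{equation}\label{eq:cut}
c(\exp_xs\xi,y)+c(\exp_x(-s\xi),y)-2c(x,y)\le-as^{4/3}.
\end{equation}
If two minimizing geodesics join $x$ to $y$, then $c(\cdot,y)$ has two distinct supergradients at $x$, and \eqref{eq:cut} holds even with $s$ in place of $s^{4/3}$.

Otherwise the minimizing geodesic $\sigma:[0,1]\to M$ carries a nonzero Jacobi field $J$ vanishing at both ends. Put $\xi=J'(0)$, and take a field $V$ along $\sigma$ with $V(0)=\xi$ and $V(1)=0$. Let $\mathcal A(s,\tau)$ be the action of the curve $\exp_\sigma(sV+\tau J)$. It is at least $c(\exp_xs\xi,y)$, with equality at $s=\tau=0$. The index form satisfies $I(J,J)=0$ and $I(V,J)=-|\xi|^2$. Hence
\[
\mathcal A(s,\tau)+\mathcal A(-s,-\tau)-2\mathcal A(0,0)\le Cs^2-2s\tau|\xi|^2+C\tau^4 .
\]
Taking $\tau$ to be a small multiple of $s^{1/3}$ proves \eqref{eq:cut}.

Since $u+c(\cdot,y)$ has a minimum at $x$, the corresponding second difference of $u$ is at least $as^{4/3}$. This contradicts $\alpha>1/3$. So the support lies in the complement $N$ of the cut locus, and Theorem \ref{th:main} applies. The image of $F$ is open and closed, hence is all of $M$.
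\end{proof}

\section{The Exponents Are Sharp}

\subsection{Polynomial costs and uniform densities}

Split $x=(s,x'')$ and $y=(y',t)$ in $\R^{n-m}\times\R^m$. Suppose that $w(s,t)$ is convex in $s$, that $P(s,t)$ is strictly convex and superlinear in $t$, and that $w+P$ is smooth. The cost $c=-x\cdot y+(w+P)(s,t)$ satisfies (A1) and (A2). The formulas
\[
x=(s,P_t),\qquad y=(w_s,t),\qquad u=t\cdot P_t-P
\]
define a set $\Gamma$ and a potential satisfying (C2), by the two convexity assumptions. The projections of $\Gamma$ have Jacobians $\det P_{tt}$ and $\det w_{ss}$. In the following two cases these agree, and we obtain calibrated cycles for Lebesgue measure.

First let $m=n-1$, $P=b|t|^{2+2/m}$ and $w=\frac12s^2|t|^2-P$, with $b$ chosen so that $\det P_{tt}=|t|^2$. Then $u$ is a multiple of $|x''|^{2n/(n+1)}$, which is $C^{1,\alpha}$ for exactly $\alpha\le\frac{n-1}{n+1}$. For $n=2$ this is an example of Heinz--Lewy type, and it is singular along a line. For $n\ge3$ the cycle is not a $C^2$ submanifold. So the dimension bound in Theorem \ref{th:surface} is attained, and that theorem has no local analogue in higher dimensions.

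Next let $n=2m$, $z=(s,t)$ and $w=P=|z|^4+4(s\cdot t)^2$. Then
\[
w_{ss}=P_{tt}=4|z|^2I+8\,s\otimes s+8\,t\otimes t .
\]
The map $F$ is a volume-preserving homeomorphism of $\R^n$. It is not Lipschitz, because $F(0,4|t|^2t)=(0,t)$. Near the origin $H\lesssim|z|^{-4}$ and $dx\approx|z|^n\,dz$, so $H$ lies in weak $L^{n/2}$.

\subsection{Every cost violating (A3w)}

In the coordinates \eqref{eq:normal} at a point of $N$, put $\mathcal Q(\xi,\eta)=\partial_\xi^2\partial_\eta^2R(0,0)$, where $\xi$ acts on $X$ and $\eta$ on $Y$. Condition (A3w) at that point says that $\mathcal Q(\xi,\eta)\le0$ whenever $\xi\cdot\eta=0$. For squared distance on the diagonal, $\mathcal Q$ on such pairs is a negative multiple of the sectional curvature \cite{L}.

\begin{theorem}\label{th:sharp}
Suppose that (A3w) fails at $(x_0,y_0)\in N$, and let $q<n/2$. There are neighborhoods of $x_0$ and $y_0$, carrying positive H\"older densities, between which the optimal map is a $W^{1,1}$ homeomorphism with $H\in L^q$ and is not Lipschitz at $x_0$.

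Suppose further that $\mathcal Q(\xi,\cdot)$ is positive definite on $\xi^\perp$ for some $\xi$, and let $p<n^2/2$. Then there is such a non-Lipschitz optimal homeomorphism with
\[
F\in W^{1,p}\cap C^{(n-1)/(n+1)} .
\]
\end{theorem}

\begin{proof}
Put $m=1$ in the first case and $m=n-1$ in the second. After dual linear changes of $X$ and $Y$, we may assume that $\mathcal Q(e_1,(0,t))=|t|^2$ for $t\in\R^m$. Write $z=(s,r,t)\in\R\times\R^{n-1-m}\times\R^m$. Fix a small $\sigma\in(0,1/3)$ and put $\beta=m(1+\sigma)$. For a function $P(z)$ chosen below, define near the origin
\[
X=(s,r,P_t),\qquad u=t\cdot P_t-P,\qquad \mathbf p=(-P_s,-P_r,t).
\]
Define $Y(z)$ by $Y-R_X(X,Y)=\mathbf p$, that is, $-Dc(X,Y)=\mathbf p$. Differentiating,
\[
\partial_zY=(I-R_{XY})^{-1}B,\qquad B=\partial_z\mathbf p+R_{XX}\,\partial_zX .
\]
Here $R_{XY}=O(|X||Y|)$ and $R_{XX}=O(|Y|^2)$. We shall arrange, for a function $\Lambda$ with $|z|^C\lesssim\Lambda\lesssim|z|$, that
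\begin{gather}
P_{tt}\approx\Lambda^{1/m}I,\qquad \det P_{tt}=\Lambda\,(1+O(|z|^\sigma)),\label{eq:P}\\
B=\begin{pmatrix}\Lambda\,(1+O(|z|^\sigma))&O(\Lambda^{1/2}|z|^\sigma)\\ O(\Lambda^{1/2}|z|^\sigma)&I+O(|z|^\sigma)\end{pmatrix},\label{eq:B}
\end{gather}
where the first row and column correspond to $s$. We shall also arrange that $u>0$ for small $z\ne0$.

\emph{First case.} Let $\zeta=(s,t)$ and $\nu=(|\zeta|^4+|r|^2)^{1/2}$, and put
\[
P=-\frac{|r|^2}2+\frac{s^2t^2}4+\frac{t^4-s^4}{24}+\frac{t^2-s^2}2\,\nu^\beta,\qquad \Lambda=\frac{|\zeta|^2}2+\nu^\beta .
\]
Direct differentiation gives
\begin{gather*}
P_{tt}=\Lambda+O(|\zeta|^2\nu^\sigma),\qquad t^2-P_{ss}=\Lambda+O(|\zeta|^2\nu^\sigma),\qquad P_{st}=O(|\zeta|^2),\\
P_{r\zeta}=O(|\zeta|\nu^\sigma),\qquad P_{rr}=-I+O(\nu^\sigma).
\end{gather*}
Moreover $|Y|^2\lesssim\Lambda$ and $Y=(0,0,t)+O(\nu)$. Therefore
\[
R_{X_1X_1}=t^2+O(|t|\nu+\nu^2+|z|\Lambda)=t^2+O(\Lambda\nu^\sigma).
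\]
These estimates give \eqref{eq:P} and \eqref{eq:B}. Finally,
\[
u=\tfrac12|r|^2+\tfrac14s^2t^2+\tfrac18t^4+\tfrac1{24}s^4+o(\nu^2),
\]
which is positive for small $z\ne0$.

\emph{Second case.} There is no variable $r$. Let $e=|s|^{2\beta}$ and $a=m/(m+2)$, and put
\[
P=\frac{m}{2a(m+1)}\,(a|t|^2+e)^{1+1/m}-\frac{|s|^{2\beta+2}}{(2\beta+1)(2\beta+2)},\qquad \Lambda=|t|^2+e .
\]
Then $P_t=(a|t|^2+e)^{1/m}t$ and $\det P_{tt}=\Lambda$. Using $\Lambda^{1/m-1}e\le e^{1/m}=|s|^{2+2\sigma}$, we find
\[
P_{ss}=-e+O(\Lambda|s|^{2\sigma}),\qquad P_{st}=O(|t||s|),\qquad P_s=O(|s|\Lambda).
\]
Hence $Y=(0,t)+O(|z|\Lambda)$ and $R_{X_1X_1}=|t|^2+O(|z|\Lambda)$. Again \eqref{eq:P} and \eqref{eq:B} follow. By strict convexity in $t$, we have $u\ge-P(s,0)$, with strict inequality if $t\ne0$. Also $-P(s,0)>0$ for small $s\ne0$.

\emph{The map is optimal.} In both cases $P_{tt}\gtrsim|t|^{2/m}I$. So $z\mapsto X$ is a homeomorphism near the origin, and its inverse is H\"older with exponent $m/(m+2)$. As a function of $X$, the partial Legendre transform $u$ is $C^1$, with gradient $\mathbf p$. By \eqref{eq:B}, $(s,Y_2,\dots,Y_n)$ is a $C^1$ coordinate system in which $Y_1$ is strictly increasing in $s$. Thus $F:X\mapsto Y$ is a homeomorphism near the origin.

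Take a small closed ball on which $F$ is injective. Since $u>0$ on its boundary, for small $Y$ the function $u+c(\cdot,Y)$ has an interior minimum. That minimum must be at $F^{-1}(Y)$. So (C2) holds, and $F$ is optimal from $F^{-1}(\bar\Omega)$ to any sufficiently small ball $\bar\Omega$ about the origin. The densities are, up to a common normalizing factor,
\[
\bar\rho=1,\qquad \rho=\frac{\det\partial_zY}{\det P_{tt}}=1+O(|z|^\sigma).
\]

\emph{The density is H\"older.} We use an elementary observation. Suppose that a function differs from a constant by $O(|z|^\sigma)$, and that away from the origin it is locally H\"older, with a fixed exponent and a constant bounded by a power of $1/|z|$. Then it is H\"older: use the first bound if $|z-z'|\ge|z|^L$ and the second otherwise, with $L$ large. This applies first to $D^2P$ and then to $\rho$. Since $z$ is H\"older in $X$, so is $\rho$.

\emph{Regularity of the map.} On the $t$-axis $|X|\approx|Y|^{1+2/m}$, so $F$ is not Lipschitz. It is H\"older with exponent $m/(m+2)$, and $C^1$ away from the origin. By \eqref{eq:P} and \eqref{eq:B},
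\[
|DF|\lesssim\Lambda^{-1/m},\qquad |(DF)^{-1}|\lesssim\Lambda^{-1},\qquad dX\approx\Lambda\,dz .
\]
In particular $F\in W^{1,1}$. In the first case, $\int H^q\,dX\lesssim\int\Lambda^{1-2q}\,dz$, which is finite when
\[
q<1+\frac{n-2}{2(1+\sigma)} .
\]
In the second, $\int|DF|^p\,dX\lesssim\int\Lambda^{1-p/m}\,dz$, which is finite when
\[
p<m+\frac{m^2}2+\frac1{2(1+\sigma)} .
\]
As $\sigma\to0$ these bounds tend to $n/2$ and $n^2/2$.
\end{proof}

\begin{remark}
Some questions remain open here. Theorem \ref{th:sharp} proves sharpness among H\"older densities, the class treated in Theorem \ref{th:main}. For $C^\infty$ densities we have shown that $n/2$ is sharp only when $n$ is even, and the threshold $n^2/2$ may not be sharp in that class when $n\ge3$. Corollary \ref{cor:surface} reduces the dimension problem on surfaces to the closure of the discontinuity set. We do not estimate that closure, nor do we prove the bound $n-1$ in higher dimensions.
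\end{remark}

\end{document}
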